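\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\PP{\mathbb P}
\def\CC{\mathbb C}
\def\cO{{\mathcal O}}
\def\cJ{{\mathcal J}}
\def\fm{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\def\Sing{\operatorname{Sing}}
\def\lct{\operatorname{lct}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title{Hypersurfaces with normal duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complex projective hypersurfaces with isolated singularities
whose dual variety is normal. In dimension at least two and degree at least
three, they are the cubic surface $xyz=w^3$, the Kummer quartic surfaces and
the Segre cubic threefold. Nothing is assumed about the type of the singular
points. In particular we obtain the list of the normal self-dual surfaces in
$\PP^3$.
\end{abstract}
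\maketitle

\section{Introduction}

A projective variety and its dual are seldom both mildly singular, and a basic
problem about projective duality is to list the cases where this happens. For
smooth varieties the main result is due to Ein \cite{ein}: a smooth nonlinear
$X\subset\PP^N$ with smooth dual and $\dim X\le 2N/3$ is a quadric, a Segre
variety $\PP^1\times\PP^m$, the Grassmannian $G(2,5)$ or the spinor tenfold.
Once arbitrary singularities are allowed, there is a large supply of self-dual
varieties, see Popov and Tevelev \cite{pt}.

The first intermediate case is that of hypersurfaces with isolated
singularities. The dual of a smooth hypersurface of degree at least three is
singular in codimension one. But three singular hypersurfaces with normal duals
have been known since the nineteenth century (see \cite[Chapters 9 and 10]{dol}):
\begin{itemize}
\item the cubic surface $xyz=w^3$, which has three points of type $A_2$ and is
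self-dual;
\item the {\it Kummer quartics}, that is, the quartic surfaces whose
singularities are sixteen nodes, which are also self-dual;
\item the {\it Segre cubic}, the unique cubic threefold with ten nodes. Its dual
is the Igusa quartic, which is singular along fifteen lines.
\end{itemize}
A recent study of the self-duality of Kummer quartics and of cubic surfaces is
\cite{cat}. We prove that the list is complete.

\begin{theo}\label{main}
Let $X\subset\PP^{n+1}$, $n\ge 2$, be a complex hypersurface of degree $d\ge 3$
with finitely many singular points. Then the dual variety $X^*$ is normal if
and only if $X$ is projectively equivalent to the cubic surface $xyz=w^3$, to a
Kummer quartic, or to the Segre cubic.
\end{theo}

\begin{coro}
A normal surface in $\PP^3$ is projectively equivalent to its dual if and only
if it is a smooth quadric, the cubic $xyz=w^3$ or a Kummer quartic. In dimension
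at least three, the smooth quadrics are the only self-dual hypersurfaces with
isolated singularities.
\end{coro}

To our knowledge this was open already for surfaces, where we know of no earlier
bound on the degree. If the singularities of $X$ are canonical, such a bound
follows at once from adjunction (Proposition \ref{can}). The difficulty is to
exclude the other singularities. They do occur when the singular locus has
positive dimension: there are normal self-dual hypersurfaces of every degree in
$\PP^5$. We do not attempt a classification in that case.

The closest result we know is Huh's classification of the homaloidal
hypersurfaces with isolated singularities \cite{huh}. It concerns the degree of
the polar map rather than the dual variety, but it also relies on Teissier's
sectional Milnor numbers.

\smallskip
In \S 2 we blow up the product of the Jacobian ideal and the ideal of the
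singular points. The bound on the dimension of an integral variety of a contact
structure implies that the strict transform of $X$ is a Cartier divisor
(Lemma \ref{rees}). If $X^*$ is normal, the blow-up must therefore be smooth
along a general plane section of $X^*$, however bad the singularities of $X$
are. We can then apply adjunction along this curve (Proposition \ref{global}).

In \S 3 we estimate the local terms of the resulting identity. B\'ezout's
theorem shows that the singular points have small Milnor numbers
(Lemma \ref{bezout}). An inequality of de Fernex, Ein and Musta\c t\u a then
shows that their discrepancies are large (Lemma \ref{disc}).

In \S 4 we compare the two and prove Theorem \ref{main}. In \S 5 we discuss
non-isolated singularities.

\section{Numerical identities}

From now until the end of \S 4, $X=\{F=0\}\subset\PP^{n+1}$ is a hypersurface of
degree $d\ge 3$ and dimension $n\ge 2$ with finitely many singular points. In
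particular it is irreducible and normal. We use the reflexivity theorem freely
\cite[Chapter 1]{gkz}.

\subsection{Preliminaries}

\begin{lemm}\label{cone}
If $X$ is not a cone, then $X^*$ is a hypersurface.
\end{lemm}

\begin{proof}
Otherwise a general point of $X^*$ is a hyperplane tangent to $X$ along a line.
On that line, the partial derivatives of $F$ are multiples of a single binary
form of degree $d-1$, so the line meets $\Sing X$. Since $\Sing X$ is finite,
all the tangent hyperplanes pass through one point, and $X$ is a cone.
\end{proof}

Let $p$ be a singular point of $X$. We take affine coordinates
$x=(x_1,\ldots,x_{n+1})$ centered at $p$, and denote by $f$ the equation of $X$
and by $J$ the ideal of the local ring generated by the partial derivatives of
$f$. Let $\mu_i=\mu_i(p)$ be the Milnor number of the restriction of $f$ to a
general $i$-dimensional linear space $L$ through $p$. Thus $\mu_0=1$, the
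multiplicity of $p$ is $\mu_1+1$, and $\mu_{n+1}$ is the usual Milnor number.
For $i\ge1$, we have $\mu_i=1$ exactly when the quadratic part of $f$ has rank
at least $i$. We need the following results of Teissier \cite{tei1,tei2}.

\medskip\noindent{\bf Fact 1}. The function $f$ is integral over $J$. The number
$\mu_i$ is the multiplicity of the ideal $J\cO_L$. It is also the mixed
multiplicity of $i$ copies of $J$ and $n+1-i$ copies of the maximal ideal.

\medskip\noindent{\bf Fact 2}. We have $\mu_i^2\le\mu_{i-1}\mu_{i+1}$. In
particular $\mu_i^{1/i}$ is a nondecreasing function of $i$.

\subsection{A blow-up}
Let $\fm$ be the ideal sheaf of the reduced set $\Sing X$, and $\cJ$ the ideal
sheaf generated by the partial derivatives of $F$. At $p$ we have
$\cJ=J+(f)$, which has the same integral closure as $J$. Let
$$\sigma:W\longrightarrow\PP^{n+1}$$
be the normalized blow-up of $\fm\cJ$. Write $\fm\cO_W=\cO_W(-Z)$ and
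$\cJ\cO_W=\cO_W(-E)$, and let $H$ be the pull-back of the hyperplane class. The
partial derivatives of $F$ define a morphism $\gamma:W\to\check\PP^{n+1}$, whose
hyperplane class is
$$H^*=(d-1)H-E.$$
Let $E_j$ be the exceptional prime divisors of $\sigma$, and $A_j$ their log
discrepancies, so that
$$Z=\sum k_jE_j,\qquad E=\sum\ell_jE_j,\qquad K_W=-(n+2)H+\sum(A_j-1)E_j,$$
for some positive integers $k_j$ and $\ell_j$.

The next lemma is a divisorial form of Teissier's formulas for the mixed
multiplicities of $\fm$ and $J$ on $X$ \cite{tei1}. Dimension counts of the kind
used in its proof are familiar from the work of L\^e and Teissier on limits of
tangent spaces \cite{lt}.

\begin{lemm}\label{rees}
The order of $\sigma^*X$ along $E_j$ is $k_j+\ell_j$. Hence the strict transform
$\hat X$ of $X$ is a Cartier divisor on $W$, of class $dH-Z-E$.
\end{lemm}

\begin{proof}
Let $p=\sigma(E_j)$, $k=k_j$ and $\ell=\ell_j$. Near a general point of $E_j$,
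choose coordinates $(s,u_1,\ldots,u_n)$ on $W$ such that $E_j=\{s=0\}$. We can
write
$$x=s^k\alpha,\qquad \nabla f=s^\ell\beta,$$
where $\alpha$ and $\beta$ are nowhere vanishing vector-valued functions. Then
$$\frac{\partial f}{\partial s}=s^{k+\ell-1}\Big(k\langle\beta,\alpha\rangle
+s\Big\langle\beta,\frac{\partial\alpha}{\partial s}\Big\rangle\Big),\qquad
\frac{\partial f}{\partial u_i}=s^{k+\ell}
\Big\langle\beta,\frac{\partial\alpha}{\partial u_i}\Big\rangle .$$
Since $f$ vanishes on $E_j$, the first formula shows that its order is at least
$k+\ell$. Suppose that it is larger. The two formulas then give
$$\langle\beta,\alpha\rangle=0\quad\text{and}\quad
\langle\beta,d\alpha\rangle=0\qquad\text{on }E_j.$$
So the map $([\alpha],[\beta])$ sends $E_j$ into the flag variety
$\PP(T^*\PP^n)\subset\PP^n\times\check\PP^n$, and its image is tangent to the
contact distribution. As the flag variety has dimension $2n-1$, this image has
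dimension at most $n-1$.

On the other hand, over a neighborhood of $p$ the variety $W$ is finite over the
closure of the graph of $x\mapsto([x],[f:\nabla f])$. On $E_j$ this map is
$([\alpha],[0:\beta])$, so the image of $E_j$ has dimension $n$. This is a
contradiction.

Thus the Cartier divisor $\sigma^*X-Z-E$ coincides with $\hat X$ as a cycle. It
also does as a scheme, because an effective Cartier divisor on a normal variety
has no embedded components.
\end{proof}

\subsection{A plane section of the dual}
We now suppose, until the end of \S 4.3, that $X$ is not a cone and that $X^*$
is normal. By Lemma \ref{cone}, $X^*$ is a hypersurface. Let $e$ be its degree.

The morphism $\gamma:\hat X\to X^*$ is birational. By Zariski's main theorem it
is an isomorphism over the complement of a closed subset of codimension at least
two. A general plane section $C$ of $X^*$ is a smooth curve of degree $e$ that
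misses this subset and $\Sing X^*$. We identify $C$ with its preimage in
$\hat X$, which is not contained in any $E_j$.

The divisor $\hat X$ is smooth along $C$, and it is Cartier by Lemma \ref{rees}.
Therefore {\it $W$ is smooth along $C$}. In particular the numbers
$c_j=E_j\cdot C$ are defined, and they are nonnegative integers. We put
$$h_j=A_j-1-k_j.$$
For each singular point $p$ we sum over the divisors $E_j$ lying over $p$, and
define
$$k(p)=\sum c_jk_j,\qquad \ell(p)=\sum c_j\ell_j,\qquad h(p)=\sum c_jh_j.$$

\begin{prop}\label{global}
We have $k(p)=\mu_n+\mu_{n-1}$ and $\ell(p)=\mu_{n+1}+\mu_n$. Moreover
\begin{align}
e(e-1)&=d(d-1)^{n-1},\label{e1}\\
\sum_p\ell(p)&=e\big((d-1)(e-1)-1\big),\label{e2}\\
\sum_ph(p)&=(n+2)\,e(e-2).\label{e3}
\end{align}
\end{prop}

\begin{proof}
The class of $C$ is $\hat X\cdot(H^*)^{n-1}$. Let $Z_p$ and $E_p$ be the parts
of $Z$ and $E$ lying over $p$. By Fact 1 and the expression of mixed
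multiplicities as intersection numbers \cite[\S 1.6.B]{laz},
$$\mu_i=-(-E_p)^i\cdot(-Z_p)^{n+1-i}.$$
Since $H$ is trivial over $p$, we get
$$k(p)=Z_p\cdot C=Z_p\cdot(-Z_p-E_p)\cdot(-E_p)^{n-1}=\mu_{n-1}+\mu_n,$$
and in the same way $\ell(p)=E_p\cdot C=\mu_n+\mu_{n+1}$.

By reflexivity, $\sigma|_C$ is the restriction of the Gauss map of $X^*$. It is
given by forms of degree $e-1$ with no common zero on $C$, so
$H\cdot C=e(e-1)$. But a general hyperplane misses $\Sing X$, so we also have
$H\cdot\hat X\cdot(H^*)^{n-1}=d(d-1)^{n-1}$. This proves \eqref{e1}. Identity
\eqref{e2} follows from $E=(d-1)H-H^*$ and $H^*\cdot C=e$.

Finally, Lemma \ref{rees} gives
$$K_W+\hat X=(d-n-2)H-E+\sum h_jE_j=H^*-(n+1)H+\sum h_jE_j.$$
Both $W$ and $\hat X$ are smooth along $C$, and $\hat X$ is isomorphic to $X^*$
near $C$. By adjunction the left-hand side has degree
$K_{X^*}\cdot C=e(e-n-2)$ on $C$. Hence
$$\sum_ph(p)=e(e-n-2)-e+(n+1)e(e-1)=(n+2)e(e-2).\qedhere$$
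\end{proof}

Given \eqref{e1}, identity \eqref{e2} is the Pl\"ucker--Teissier formula for the
class. Note that \eqref{e1} implies $e\ge3$, and then \eqref{e2} implies that
$X$ is singular.

\section{Local estimates}

\subsection{Limits of tangent hyperplanes}
Let $p^\perp\subset\check\PP^{n+1}$ be the set of hyperplanes through the
singular point $p$. Let
$$D_p=\gamma(\hat X\cap\sigma^{-1}(p))\subset p^\perp$$
be the set of limits at $p$ of tangent hyperplanes to $X$. Denote by $r(p)$ the
number of points of $C$ lying over $p$. It is positive because $k(p)>0$. Since
$C$ is general, $r(p)$ is the sum of the degrees of the $(n-1)$-dimensional
components of $D_p$.

If the projectivized tangent cone at $p$ is reduced, then $D_p$ contains the
dual of each of its components. Indeed, a smooth point of the projectivized cone
is the tangent direction of an arc in $X$, along which $[\nabla f]$ tends to the
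gradient of the initial form of $f$.

\begin{lemm}\label{bezout}
For every singular point, $\mu_n+\mu_{n-1}+r(p)\le e$.
\end{lemm}

\begin{proof}
Let $c$ be a point of $C$ over $p$, and $s$ a local parameter at $c$. Write
$\sigma(s)=[1:x(s)]$ and $\gamma(s)=[\xi_0(s):\xi(s)]$, with $(\xi_0,\xi)$
holomorphic and nonvanishing. The hyperplane $\gamma(s)$ is tangent to $X$ at
$\sigma(s)$, so
$$\xi_0+\langle\xi,x\rangle=0,\qquad\langle\xi,x'\rangle=0.$$
Hence $\xi_0(0)=0$ and $\xi_0'=-\langle\xi',x\rangle$. The order of $x$ at $c$
is $(Z\cdot C)_c$, so the order of $\xi_0$ is at least $(Z\cdot C)_c+1$.

Now $\xi_0$ is the equation of the hyperplane $p^\perp$, which does not contain
the general plane section $C$. Summing over $c$ gives $k(p)+r(p)\le e$.
\end{proof}

\subsection{Discrepancies}
We use two results on log canonical thresholds. The idea of combining them on a
general linear section comes from birational rigidity, see \cite{dfem2}.

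\medskip\noindent{\bf Fact 3} (\cite{dfem}). If $\fa$ is a proper ideal of
finite colength and multiplicity $m$ in the local ring of $\CC^i$ at the origin,
then $\lct(\fa)\ge i\,m^{-1/i}$.

\medskip\noindent{\bf Fact 4} (inversion of adjunction, \cite[\S 7]{kol}). Let
$S$ be a smooth divisor in a smooth variety $Y$. Let $B$ be a nonnegative
combination of divisors and ideals, none of which vanishes identically on $S$.
If $(S,B|_S)$ is log canonical at a point, then so is $(Y,S+B)$.

\begin{lemm}\label{disc}
If $E_j$ lies over $p$, then
\begin{align}
h_j&\ge(n-1)\,\mu_{n-1}^{-1/(n-1)}\,\ell_j,\label{d1}\\
h_j&\ge n\,\mu_n^{-1/n}\,\ell_j-1.\label{d2}
\end{align}
\end{lemm}

\begin{proof}
Let $1\le i\le n$ and $\lambda=i\,\mu_i^{-1/i}$. Let $L$ be the intersection of
general hyperplanes $L_1,\ldots,L_{n+1-i}$ through $p$. By Facts 1 and 3, the
pair $(L,(J\cO_L)^\lambda)$ is log canonical at $p$. Applying Fact 4 once for
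each hyperplane, we see that
$$(\CC^{n+1},\ L_1+\cdots+L_{n+1-i},\ J^\lambda)$$
is log canonical at $p$. Each hyperplane has order at least $k_j$ along $E_j$,
so
$$A_j\ge(n+1-i)k_j+\lambda\ell_j.$$
For $i=n-1$ this gives $h_j\ge k_j-1+\lambda\ell_j$, hence \eqref{d1}. For $i=n$
it gives \eqref{d2}.
\end{proof}

\section{The classification}

Let $t$ be the largest value of $\mu_{n-1}(p)^{1/(n-1)}$ over the singular
points. Combining \eqref{d1} with \eqref{e2} and \eqref{e3} gives the lower
bound
\begin{equation}\label{low}
(n+2)(e-2)\,t\ \ge\ (n-1)\big((d-1)(e-1)-1\big).
\end{equation}
Lemma \ref{bezout} and Fact 2 give the upper bound
\begin{equation}\label{up}
t^{n-1}(t+1)\ \le\ e-1.
\end{equation}

\subsection{Dimension at least three}

\begin{prop}\label{high}
If $n\ge3$, then $n=d=3$, $e=4$ and $t=1$.
\end{prop}

\begin{proof}
Put $a=d-1\ge2$. Since $a(e-1)-1>a(e-2)$, inequality \eqref{low} gives
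$t>\frac{n-1}{n+2}\,a$. By \eqref{up} and \eqref{e1},
$$(t^2)^{n-1}(t+1)^2<e(e-1)=a^{n-1}(a+1),$$
so $t^2<a$. It follows that
$$a<\Big(\frac{n+2}{n-1}\Big)^2.$$
Thus $a\le6$ if $n=3$, and $a\le 3$ if $n\ge4$.

If $n=3$ and $a=6$, then $e(e-1)=252$, which has no integer solution. Otherwise
$a$ is a prime power. Then $a^{n-1}$ divides one of the coprime integers $e$ and
$e-1$, and the other one is at most $a+1$. Hence $a^{n-1}\le a+2$, which forces
$a=2$, $n=3$ and $e=4$. Finally $t^2$ is a positive integer smaller than $a$, so
$t=1$.
\end{proof}

\subsection{The case of surfaces}

\begin{prop}\label{surf}
If $n=2$, then $e=d\le4$ and $t=1$.
\end{prop}

\begin{proof}
By \eqref{e1} we have $e=d$, and Proposition \ref{global} reads
$$\sum_p\ell(p)=d^2(d-2),\qquad\sum_ph(p)=4d(d-2).$$
Here $t+1$ is the largest multiplicity of a point of $X$. Inequalities
\eqref{low} and \eqref{up} become $t^2+t+1\le d\le4t$. So either $t=1$ and
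$d\le4$, or $t=2$ and $d\in\{7,8\}$. We must exclude the second case.

In that case, choose a singular point $p$ with $h(p)\le\frac4d\,\ell(p)$. At a
double point we have $h(p)\ge\ell(p)$ by \eqref{d1}, so $p$ is a triple point.
Thus $\mu_1=2$ and $\mu_2\ge4$, and Lemma \ref{bezout} gives
$$\mu_2+r(p)\le d-2.$$
Summing \eqref{d2} over the divisors above $p$, and using $\sum c_j\le k(p)$, we
get $h(p)\ge2\mu_2^{-1/2}\ell(p)-k(p)$. Therefore
\begin{equation}\label{triple}
\Big(\frac2{\sqrt{\mu_2}}-\frac4d\Big)(\mu_3+\mu_2)\le\mu_2+2.
\end{equation}
There are three possibilities.

\begin{enumerate}
\item $d=8$ and $\mu_2=5$. By Fact 2, $\mu_3\ge13$. Then the left-hand side of
\eqref{triple} is at least $36/\sqrt5-9>7$, a contradiction.
\item $d=8$ and $\mu_2=4$. Then $r(p)\le2$, and \eqref{triple} gives
$\mu_3\le8$.
\item $d=7$ and $\mu_2=4$. Then $r(p)=1$, and \eqref{triple} gives
$\mu_3\le10$.
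\end{enumerate}

By Arnold's classification \cite[\S 15]{agv}, the triple points of surfaces with
Milnor number at most ten are the following.
$$\begin{array}{l|c|l}
\text{type} & \mu_3 & \text{projectivized tangent cone}\\ \hline
T_{3,3,3} & 8 & \text{smooth cubic}\\
T_{3,3,4},\ T_{3,3,5} & 9,\ 10 & \text{nodal cubic}\\
T_{3,4,4} & 10 & \text{conic and secant line}\\
Q_{10} & 10 & \text{cuspidal cubic}
\end{array}$$
In case (2), $D_p$ contains the dual of a smooth cubic, so $r(p)\ge6$. In case
(3), it contains the dual of an irreducible conic or cubic, so $r(p)\ge2$. Both
cases are therefore impossible.
\end{proof}

\subsection{Cubics and quartics}
It remains to identify the singular points when $(n,d)$ is $(2,3)$, $(2,4)$ or
$(3,3)$. In these cases $\mu_{n-1}=1$ at each singular point, so its corank is
at most two. If moreover $\mu_n=1$, the corank is at most one and the point is
of type $A_\mu$, with $\mu=\mu_{n+1}$.

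\begin{prop}\label{cubic}
If $n=2$ and $d=3$, then $X$ is the cubic $xyz=w^3$.
\end{prop}

\begin{proof}
By Lemma \ref{bezout}, each singular point has $\mu_2=1$ and $r(p)=1$. A node
has $r(p)\ge2$, so each singular point is of type $A_\mu$ with $\mu\ge2$. By
\eqref{e2}, $\sum(\mu+1)=9$. The minimal resolution of a cubic surface with
rational double points has Picard number seven, so $\sum\mu\le6$.

There are thus at least three singular points. This forces exactly three, all of
type $A_2$. Up to projective equivalence, $xyz=w^3$ is the only cubic surface
with these singularities \cite{bw}.
\end{proof}

\begin{prop}\label{nodes}
If $(n,d)=(2,4)$, then $X$ is a Kummer quartic. If $(n,d)=(3,3)$, then $X$ is
the Segre cubic.
\end{prop}

\begin{proof}
In both cases $e=4$. The pair $(\sum\ell(p),\sum h(p))$ equals $(32,32)$ for
$n=2$ and $(20,40)$ for $n=3$, so that $\sum h(p)=(n-1)\sum\ell(p)$. By
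\eqref{d1} we have $h_j\ge(n-1)\ell_j$ for all $j$. Equality must therefore hold
whenever $c_j>0$, and for such $j$ inequality \eqref{d2} becomes
\begin{equation}\label{last}
\big(n\,\mu_n^{-1/n}-n+1\big)\,\ell_j\le1.
\end{equation}
By Lemma \ref{bezout}, $\mu_n+r(p)\le3$.

Suppose that $\mu_n=2$ at some point $p$, so that $r(p)=1$. The coefficient of
$\ell_j$ in \eqref{last} is $\sqrt2-1$ or $3\cdot2^{-1/3}-2$, and both numbers
exceed $1/3$. Hence $\ell_j\le2$ whenever $c_j>0$, and
$$\mu_{n+1}+2=\ell(p)\le2k(p)=6.$$
A singular point of corank two and Milnor number at most four is of type $D_4$.
So in suitable analytic coordinates
$$f=xy(x+y)+z_1^2+\cdots+z_{n-1}^2.$$
For every $u\in\CC^{n-1}$ there is an arc in $X$ with $y=s$, $z=s^2u$ and
$x=O(s^2)$. Along this arc, $[f_x:f_y:f_z]$ tends to $[1:0:2u]$. These limits
are dense in a hyperplane of $p^\perp$. Exchanging $x$ and $y$ gives a second
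hyperplane contained in $D_p$, which contradicts $r(p)=1$.

So $\mu_n=1$ at every singular point. Now \eqref{last} gives $\ell_j=1$ whenever
$c_j>0$, hence $\mu_{n+1}+1=\ell(p)\le k(p)=2$. All the singular points are
therefore nodes, and each has $\ell(p)=2$. There are sixteen of them if $n=2$,
and ten if $n=3$. A cubic threefold with ten nodes is projectively equivalent to
the Segre cubic \cite{dol2}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
The cubic $xyz=w^3$ and the Kummer quartics are normal and self-dual. The Igusa
quartic is a hypersurface whose singular locus has codimension two, so it is
normal.

Conversely, suppose that $X^*$ is normal. If $X$ is not a cone, we apply
Propositions \ref{high}, \ref{surf}, \ref{cubic} and \ref{nodes}.

If $X$ is a cone, its base is a smooth hypersurface $Y\subset\PP^n$ of degree
$d$, and $X^*\simeq Y^*$. For $n\ge3$, we saw at the end of \S 2 that $Y^*$
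cannot be normal. For $n=2$, the curve $Y$ has a flex, so $Y^*$ has a singular
branch and is not normal either.
\end{proof}

The corollary follows, since the dual of a singular quadric is not a
hypersurface and the dual of the Segre cubic has degree four.

\section{Non-isolated singularities}

For canonical singularities the degree remains bounded, whatever the dimension
of the singular locus.

\begin{prop}\label{can}
Let $X\subset\PP^{n+1}$ be a hypersurface of degree $d$ with canonical
singularities, such that $X^*$ is a normal hypersurface. Then $d\le n+2$.
\end{prop}

\begin{proof}
Let $\tilde X$ be a resolution of $X$ on which the Gauss map is a morphism. As
in \S 2.3, a general plane section $C$ of $X^*$, of degree $e$, has a
neighborhood over which this morphism is an isomorphism. The divisor
$K_{\tilde X}-(d-n-2)H$ is effective and exceptional over $X$, so it does not
contain $C$. Hence
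$$e(e-n-2)\ge(d-n-2)\,e(e-1),$$
which is impossible if $d\ge n+3$.
\end{proof}

Without a hypothesis on the singularities there is no such bound.

\medskip\noindent{\it Example}. Let $x,y\in\CC^3$ and $d\ge3$. Let $P(x)$ and
$Q(x)$ be forms of degrees $d$ and $d-2$, defining plane curves that meet
transversely. Consider
$$X=\{Q(x)\langle x,y\rangle+P(x)=0\}\subset\PP^5.$$
At a singular point with $x\neq0$ we would have $P=Q=0$ and
$\langle x,y\rangle\nabla Q+\nabla P=0$, which contradicts transversality. So
$\Sing X$ is the plane $\{x=0\}$, and $X$ is normal.

The function $R=P/Q$ is homogeneous of degree two. The tangent hyperplane at a
general point of $X$ is $(\xi,\eta)=(y+\nabla R(x),x)$, and Euler's identity
gives $\langle\xi,\eta\rangle=R(\eta)$. The Gauss map is generically injective,
so
$$X^*=\{Q(\eta)\langle\xi,\eta\rangle-P(\eta)=0\}.$$
Thus $X$ is self-dual. For $d\ge7$ its singularities are not canonical.

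\medskip\noindent{\it Question}: Is the degree of a normal hypersurface of
$\PP^4$ whose dual is a normal hypersurface bounded?

\end{document}
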